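\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{lem}[thm]{LEMMA}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sN}{\mathsf N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ts}{\tilde\sigma}
\allowdisplaybreaks

\begin{document}
\title{The Ground State Energy of the One-Component Charged Bose Gas
to All Orders}
\author{Claude}
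\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the thermodynamic ground state energy density of the
one-component charged Bose gas has a complete asymptotic expansion in
powers of $\rho^{-1/4}$ at high density $\rho$. Foldy's formula,
established by Lieb and Solovej and by Solovej, is the first term. The
second term is $I_1\rho$, where $I_1$ is an explicit positive
constant. The upper and lower bounds agree to every order.
\end{abstract}

\section{Introduction and main results}

Foldy \cite{F} predicted in 1961, on the basis of Bogolubov's theory,
that charged bosons in a neutralizing background of high density $\rho$
have energy $-I_0\rho^{5/4}$ per unit volume. A few years later Lee and
Feenberg \cite{LF}, Brueckner \cite{Br}, and Woo and Ma \cite{WM} found
a correction of order $\rho$ by non-rigorous variational and
perturbative calculations.

Conlon, Lieb, and Yau \cite{CLY} confirmed the exponent $5/4$. The lower
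bound with Foldy's constant is due to Lieb and Solovej \cite{LS}.
Solovej \cite{S} completed the proof of Foldy's formula with the upper
bound $-I_0\rho^{5/4}+C\rho^{7/6}$. To our knowledge not even the order
of the first correction has been established since.

In this paper we determine that correction and prove that the expansion
continues to all orders. The two-component gas, which is also treated in
\cite{S}, is not considered here.

For $N$ bosons in a cube $\Lambda\subset\R^3$ with Dirichlet boundary
conditions, the Hamiltonian is
\begin{multline*}
H^{(1)}_N=\sum_{i=1}^N\Bigl(-\tfrac12\Delta_i
-\rho\int_\Lambda\frac{dy}{|x_i-y|}\Bigr)\\
+\sum_{i<j}\frac1{|x_i-x_j|}
+\frac{\rho^2}2\iint_{\Lambda\times\Lambda}\frac{dx\,dy}{|x-y|}.
\end{multline*}
Let $E^{(1)}(N)$ be its ground state energy. Lieb and Narnhofer
\cite{LN} proved the existence of the limit along neutral systems,
$$
e(\rho)=\lim_{N\to\infty,\ |\Lambda|=N/\rho}E^{(1)}(N)/|\Lambda| .
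$$
This is the only result on the charged gas that we shall assume.

Given momenta $k_1,k_2,k_3\in\R^3$ with $k_1+k_2+k_3=0$, put
$\omega_j=(|k_j|^4+4)^{1/2}$ and
\begin{equation}\label{eq:symbols}
u_j=\frac{\omega_j-k_j^2}{2k_j^2},\qquad S_j=\frac{k_j^2}{\omega_j},
\qquad A=\sum_{i<j}k_i\cdot k_j\,u_iu_j .
\end{equation}

\begin{thm}[Foldy's formula to all orders]\label{thm:main}
There are real numbers $I_0,I_1,I_2,\ldots$ such that for every integer
$J\ge1$
$$
e(\rho)=-I_0\rho^{5/4}+\sum_{j=1}^{J-1}I_j\,\rho^{(5-j)/4}
+O\bigl(\rho^{(5-J)/4}\bigr)\qquad\text{as }\rho\to\infty .
$$
Here $I_0=(2/\pi)^{3/4}\int_0^\infty(1+x^4-x^2\sqrt{x^4+2})\,dx$ is
Foldy's constant, and
\begin{equation}\label{eq:I1}
I_1=\frac1{24\pi^4}\iint S_1S_2S_3\Bigl(u_1u_2u_3\sum_{j=1}^3k_j^2
-\frac{2A^2}{\omega_1+\omega_2+\omega_3}\Bigr)dk_1\,dk_2 .
\end{equation}
The integral converges and $I_1>0$.
\end{thm}

In particular $e(\rho)=-I_0\rho^{5/4}+I_1\rho+O(\rho^{3/4})$, so the
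error in Foldy's formula is exactly of order $\rho$. No logarithm occurs
at any order. We make no claim about convergence of the series.

The closest result of this type that we know is that of Bo{\ss}mann,
Petrat, and Seiringer \cite{BPS}, who expand the energy of confined
mean-field bosons to all orders in $1/N$. In that setting the expected
number of excited particles stays bounded. Here the thermodynamic limit
is taken first, and we use a different method.

In Sect.~\ref{sec:construction} we construct an approximate ground state
on a torus. Its logarithm is a polynomial in the density fluctuations.
As a formal scheme this goes back to Bogolubov and Zubarev \cite{BZ}
(see also \cite{Fe}), and we claim no novelty for the formal series. Our
task is to estimate the remainder and to control the configurations
where the fluctuations are large.

In Sect.~\ref{sec:upper} we prove the upper bound. Large fluctuations
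are removed from the trial state by means of a Lyapunov function, a
standard tool for diffusions.

In Sect.~\ref{sec:lower} we prove the lower bound from the vector field
form of Barta's inequality \cite{Ba}. We switch the vector field off
where the fluctuations are large. The Coulomb energy in those regions
pays for the resulting errors.

In Sect.~\ref{sec:series} we deduce Theorem~\ref{thm:main}.

The passage to the torus requires a comparison of the periodic and the
Dirichlet gas, with a rate. Whether the two have the same limit is a
question mentioned in \cite{S}. We give the comparison in
Appendix~\ref{sec:appendix}, using the simplex localization of Graf and
Schenker \cite{GS} in the way Lewin, Lieb, and Seiringer \cite{LLS1,LLS2}
use it for the uniform electron gas. Related equivalences are proved in
\cite{LLS3} for classical particles and in \cite{Cs} for fermions.

\section{The approximate ground state construction}
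\label{sec:construction}

We measure lengths in units of $(4\pi\rho)^{-1/4}$ and put
$h=(4\pi)^{3/4}\rho^{-1/4}$ and $G(x)=(4\pi|x|)^{-1}$. The density
becomes $1/h$, and the Hamiltonian becomes $\frac12(4\pi\rho)^{1/2}$
times
$$
-\sum_i\Delta_i+h\iint_{x\ne y}G(x-y)\,d\nu(x)\,d\nu(y),\qquad
\nu=\sum_i\delta_{x_i}-h^{-1}1_\Lambda .
$$
If $\eps(h)$ is the thermodynamic energy density of this operator, then
\begin{equation}\label{eq:scaling}
e(\rho)=\tfrac12(4\pi\rho)^{5/4}\eps(h).
\end{equation}

Let $\T=(\R/L\Z)^3$, where $L$ and $N=L^3/h$ are integers. We identify
functions and measures on $\T$ with periodic ones on $\R^3$. For a kernel
$v$ on $\R^3$ we write $v_L(x)=L^{-3}\sum_{k\neq0}\hat v(k)e^{ikx}$, with
$k\in(2\pi/L)\Z^3$.

Fix a radial Schwartz function $\varrho\ge0$ of integral one, such that
$\hat\varrho\ge0$ is supported in the unit ball. Let $a=L^{-8}$ and
$\varrho_a=a^{-3}\varrho(\cdot/a)$. Define
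\begin{gather*}
\hat\chi^0(k)=\tfrac12\bigl(\sqrt{|k|^4+4}-k^2\bigr),\qquad
\chi=\varrho_a*\chi^0,\\
\hat u=\hat\chi/k^2,\qquad \omega=k^2+2\hat\chi,\qquad
\hat G^a=\hat\chi+\hat\chi^2/k^2 .
\end{gather*}
Since
\begin{equation}\label{eq:riccati}
(\hat\chi^0)^2+k^2\hat\chi^0=1,
\end{equation}
we have $\hat\varrho(ak)^2\hat G\le\hat G^a\le\hat G$. The function
$\hat\chi^0$ is a smooth symbol of order $-2$. Hence $\chi^0\in L^1\cap
L^2$, and away from the origin $\chi^0$ is smooth and rapidly decreasing
with all derivatives. Moreover $\int\chi=1$, and $\omega\ge1$ for large
$L$.

\begin{prop}[Reduction to the torus]\label{prop:torus}
Let $E$ be the ground state energy of
$H=-\sum_i\Delta_i+h\sum_{i\ne j}G^a_L(x_i-x_j)$ on $\T^N$. There is a
constant $C$ such that for $h\le1$ and $L\ge C$
$$
|\eps(h)-L^{-3}E|\le Ch^{-1}L^{-1/4},\qquad |\eps(h)|\le Ch^{-1}.
$$
\end{prop}
The proof is in Appendix~\ref{sec:appendix}.

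\subsection{The local energy}

A configuration $(x_1,\ldots,x_N)$ defines the measures
$m=h\sum_i\delta_{x_i}$ and $\sigma=m-1$. For any real measure $\sigma$
on $\T$ which is \emph{neutral}, that is, of total mass zero, we write
$$
m=1+\sigma,\qquad \cE=\nabla G_L*\sigma,\qquad
b=\nabla u_L*\sigma=\chi*\cE .
$$
Thus $\nabla\cdot\cE=-\sigma$ and $\nabla\cdot b=-\chi*\sigma$.

By a \emph{polynomial} we mean a real, translation invariant polynomial
$f$ in the Fourier coefficients $\hat\sigma(k)$, $0<|k|\le C/a$. It is
defined on all distributions, and by translation invariance it has no
linear term. With $D$ denoting the derivative in $\sigma$, put
\begin{gather*}
v_f(x)=Df(\sigma)[-\nabla\delta_x],\qquad
\tau_f(x)=\sum_{\mu=1}^3D^2f(\sigma)[\partial_\mu\delta_x,
\partial_\mu\delta_x],\\
\Omega f=Df(\sigma)[\omega\sigma],
\end{gather*}
where $\omega$ acts as a Fourier multiplier. Note that
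$\int v_f\cdot d\alpha=-Df[\nabla\cdot\alpha]$.

Let $U=\frac12\int u_L*\sigma\,d\sigma+f(\sigma)$. On configurations,
\begin{gather*}
h^{-1}\nabla_iU=(b+v_f)(x_i),\\
h^{-1}\Delta_iU=\nabla\cdot(b+v_f)(x_i)+h\chi_L(0)+h\tau_f(x_i).
\end{gather*}
Hence $hHe^{-U/h}=\cL(\sigma)e^{-U/h}$, where
\begin{multline}\label{eq:L}
\cL(\sigma)=\int G^a_L*\sigma\,d\sigma-hL^3G^a_L(0)\\
+\int\bigl(\nabla\cdot(b+v_f)-|b+v_f|^2+h\chi_L(0)+h\tau_f\bigr)dm .
\end{multline}
We use (\ref{eq:L}) to define $\cL$ for every neutral $\sigma$. By the
definitions of $G^a$ and $\omega$,
\begin{gather}
\int G^a_L*\sigma\,d\sigma=\int\chi*\sigma\,d\sigma+\int|b|^2dx,
\label{eq:Gsplit}\\
\int\nabla\cdot v_f\,d\sigma-2\int b\cdot v_f\,dx=-\Omega f.\nonumber
\end{gather}
With $\eps_{0,L}=\chi_L(0)-G^a_L(0)=-L^{-3}\sum_{k\neq0}\hat\chi^2/k^2$
we therefore have
\begin{gather}
\cL=hL^3\eps_{0,L}-\Omega f+\cR(f),\label{eq:HJ}\\
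\cR(f)=-\int|b|^2d\sigma-2\int b\cdot v_f\,d\sigma-\int|v_f|^2dm
+h\int\tau_f\,dm .\nonumber
\end{gather}
We shall choose $f$ so that $\cL$ is almost constant when $\sigma$ is
small.

\subsection{Norms for the density fluctuations}

Fix $J\geq 1$. Until the end of Sect.~\ref{sec:lower} we assume that $h$
is small and
\begin{equation}\label{eq:range}
h^{-4(J+1)}\le L\le h^{-8(J+1)} .
\end{equation}
We use the parameters
$$
\eta=h^{1/50},\qquad r=\eta^4,\qquad\ell=\eta^{-\gamma},
$$
where $0<\gamma<1$, and a fixed integer $p$ so large that
$\ell^p\ge h^{-12(J+1)}$.

Constants $c,C>0$ may depend on $J,\gamma,p$, but never on $h$, $L$, or
the configuration. We write $X\preceq Y$ if $X\le C\ell^dY$ with an
exponent $d$ that depends \emph{only on $J$}. For instance
$\log L\preceq1$ and $\log(1/a)\preceq1$. Only finitely many exponents
$d$ will occur. We choose $\gamma$ so small that $\eta\ell^d\le\ell^{-1}$
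for all of them, and then we choose $p$.

Let $Y$ be the kernel of $(1-\Delta)^{-1}$ on $\R^3$, and let
$$
K(x)=\frac{e^{-|x|}-e^{-|x|/r}}{4\pi(1-r^2)|x|}
$$
be that of $(1-\Delta)^{-1}(1-r^2\Delta)^{-1}$. Then $0<K\le C/r$ and
$|\nabla K|\le Cr^{-2}$, and $K(x)\ge c/(r+|x|)$ for $|x|\le10$. For a
measure $\alpha$ supported in a unit ball put
$\|\alpha\|_K^2=\int K*\alpha\,d\alpha$. This norm lies between the
$H^{-2}$ and $H^{-1}$ norms. Since $K>0$, the inequality
$|\alpha|\le\alpha'$ implies $\|\alpha\|_K\le\|\alpha'\|_K$. Moreover,
\begin{equation}\label{eq:K}
c\Bigl|\int d\alpha\Bigr|\le\|\alpha\|_K\le C\eta^{-2}\int d|\alpha|,
\qquad\|g\alpha\|_K\le C\|g\|_{H^2}\|\alpha\|_K .
\end{equation}
For the last bound, note that the dual norm is equivalent to
$\|\cdot\|_{H^1}+r\|\cdot\|_{H^2}$, and that multiplication by a function
in $H^2(\R^3)$ is bounded on $H^1$ and on $H^2$.

Fix a smooth radial $\phi\ge0$, supported in the unit ball, with
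$\int\phi=1$ and $\phi(0)>0$. Let $\phi_z=\phi(\cdot-z)$. For a measure
$\alpha$ on $\T$, a neutral measure $\sigma$, and $s\in\{1,\infty\}$ we
define
\begin{gather*}
[\alpha](z)=\eta^{-1}\|\phi_z\alpha\|_K+\bigl\|\phi_z|\alpha|\bigr\|_K,
\qquad\|\alpha\|_s=\|[\alpha]\|_{L^s(\T)},\\
|\alpha|_s=\bigl\|\phi*|\alpha|\bigr\|_{L^s(\T)},\qquad
\|\sigma\|^*_s=\|\sigma\|_s+\|\cE\|_s .
\end{gather*}
Thus $[\alpha]\le1$ means that $\alpha$ has bounded local mass and is of
size $\eta$ in a weak sense. For a continuous function $g$, let
$\{g\}(z)$ be the least constant such that
$[g\alpha](z)\le\{g\}(z)[\alpha](z)$ for all $\alpha$. Vectors are
treated componentwise.

The symbol $\cA$ denotes convolution with a non-negative kernel bounded
by $C_j(1+|x|)^{-j}$ for every $j$. The kernel may change from line to
line.

\begin{lem}\label{lem:norms}
Let $\alpha$ be a measure and $\sigma$ a neutral measure on $\T$.
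\begin{itemize}
\item[(a)] $[\kappa*\alpha]\le|\kappa|*[\alpha]$ for finite measures
$\kappa$, and $[\alpha]\le\cA[\alpha]$. Both bounds also hold for each of
the two terms of $[\alpha]$.
\item[(b)] $|\int d\alpha|\le C\eta\|\alpha\|_1$ and
$c|\alpha|_s\le\|\alpha\|_s\le C\eta^{-3}|\alpha|_s$. Moreover
$\|Y*\alpha\|_s+\|\nabla Y*\alpha\|_s\le C\eta^{-1}|\alpha|_s$.
\item[(c)] $|g(z)|\le\{g\}(z)\le C\min\bigl(\|g\|_{H^2(B(z,2))},\,
\eta^{-1}\|g\|_{L^\infty(B(z,1))}\bigr)$.
\item[(d)] $\{b\}\le\eta\,\cA([\sigma]+[\cE])$.
\item[(e)] If $\sigma=\nabla\cdot\alpha$, then
$\|\sigma\|^*_s\preceq\|\sigma\|_s+\|\alpha\|_s$.
\item[(f)] $\|e^{-t\omega}\sigma\|_s^*\le Ce^{-t/2}\|\sigma\|^*_s$, and
$\|e^{-t\omega}\partial^\beta\alpha\|^*_s\preceq
t^{-|\beta|/2}e^{-t/3}\|\alpha\|_s$ for $|\beta|=1,2$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The first bound is the triangle inequality. For the second, write
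$\phi_z\alpha=\int\phi_z\phi_y\alpha\,dy$ and use (\ref{eq:K}).

(b) The first two statements follow from (\ref{eq:K}). For the last, the
embedding $L^{6/5}\subset H^{-1}$ gives $[Y](z)+[\nabla Y](z)\le
C\eta^{-1}e^{-|z|}$ on $\R^3$. We integrate translates of this bound
against $|\alpha|$.

(c) Take $\alpha=\delta_z$ for the lower bound. The upper bounds follow
from (\ref{eq:K}), $H^2\subset L^\infty$, and the monotonicity of
$\|\cdot\|_K$.

(d) By (\ref{eq:riccati}), $\chi=Y*\lambda$ with
$\lambda=\varrho_a*(\delta+\chi^0-\chi^0*\chi^0)$. All moments of
$|\lambda|$ are bounded uniformly in $a$. Since
$(1-\Delta)\cE=\cE+\nabla\sigma$,
$$
b=Z*(\lambda*\cE)+\nabla Z*(\lambda*\sigma),\qquad
Z=Y*Y=e^{-|x|}/8\pi .
$$
By (a) it is enough to show, for $T=Z$ or $\partial_\mu Z$ and smooth
$\alpha$, that
$$
\{T*(\phi_y\alpha)\}(z)\le C\eta e^{-|y-z|}[\alpha](y).
$$
For $|y-z|\ge4$ this follows from the $H^2$ bound in (c), because all
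derivatives of $T$ are $O(e^{-|x|})$ for $|x|\ge1$. For $|y-z|<4$ let
$T'=T*r^{-3}\phi(\cdot/r)$. Then $(1+k^2)|\hat T'|\le C\hat K^{1/2}$, so
$\|T'*(\phi_y\alpha)\|_{H^2}\le C\eta[\alpha](y)$. From $|T|\le C$ and
$|\nabla T|\le C/|x|$ we get $|T-T'|\le Cr/(r+|x|)\le CrK$ for
$|x|\le10$. On $B(z,1)$ the Cauchy--Schwarz inequality thus gives
$$
|(T-T')*(\phi_y\alpha)|\le CrK(0)^{1/2}\bigl\|\phi_y|\alpha|\bigr\|_K
\le C\eta^2[\alpha](y).
$$
We apply the two bounds in (c) to the two pieces.

(e) By Newton's theorem $\kappa_0=\nabla G-\nabla G*\phi$ is integrable
with compact support. We have
\begin{equation}\label{eq:kappa0}
\cE=\kappa_0*\sigma+\phi*\cE .
\end{equation}
Here $\phi*\cE=(\nabla^2G_L*\phi)*\alpha$, and
$\|\nabla^2G_L*\phi\|_{L^1(\T)}\le C\log L$. Now use (a).

(f) By (a) and (e) it suffices to show that the kernel of
$\partial^\beta e^{-t\omega}$ has $L^1(\R^3)$ norm at most
$Ct^{-|\beta|/2}e^{-t/2}$ for $|\beta|\le2$. For $t\le1$ we write
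$e^{-t\omega}=e^{t\Delta}e^{-2t\hat\chi}$. The kernel of the second
factor is $\delta$ plus a function of $L^1$ norm $O(t)$. For $t\ge1$ the
$L^1$ norm is at most $C\|k^\beta e^{-t\omega}\|_{H^2}\le Ct^2e^{-t}$.
\end{proof}

\subsection{The iteration}

We identify a homogeneous polynomial $f$ of degree $j\ge1$ with its
symmetric $j$-linear form. Let $\sN_0(f)$ be the least constant such that
$$
|f(\sigma_1,\ldots,\sigma_j)|\le\sN_0(f)\prod_i\|\sigma_i\|^*_{s_i}
$$
for neutral $\sigma_i$, whenever one $s_i$ is $1$ and the others are
$\infty$. Let $\sN_2(f)$ be the least constant for which this bound holds
also when one or two arguments are derivatives
$\partial^{\beta_i}\alpha_i$ of arbitrary measures, with $\beta_i\ne0$
and $\sum|\beta_i|\le2$. Such an argument contributes the factor
$\|\alpha_i\|_{s_i}$. For a general polynomial we sum over the
homogeneous parts and ignore the constant term. All degrees below are
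bounded in terms of $J$.

\begin{lem}\label{lem:poly}
If $R$ is a polynomial with $R(0)=0$, then
$\sN_2(\Omega^{-1}R)\preceq\sN_0(R)$. For polynomials $f$ and $g$,
\begin{align*}
\sN_0\bigl({\textstyle\int}|b|^2d\sigma\bigr)&\le C\eta^3,\\
\sN_0\bigl({\textstyle\int}b\cdot v_f\,d\sigma\bigr)&\le C\eta\,\sN_2(f),\\
\sN_0\bigl({\textstyle\int}v_f\cdot v_g\,dm\bigr)&\le
C\eta^{-2}\sN_2(f)\sN_2(g),\\
\sN_0\bigl({\textstyle\int}\tau_f\,dm\bigr)&\le C\eta^{-6}\sN_2(f).
\end{align*}
\end{lem}

\begin{proof}
We have $\Omega^{-1}R(\sigma)=\int_0^\infty R(e^{-t\omega}\sigma)\,dt$,
and we apply Lemma~\ref{lem:norms}(f) to each argument. Since $R$
involves only momenta $|k|\le C/a$, its value is unchanged if an argument
is convolved with a suitable Schwartz function of scale $a$. By (a) and
(e), each derivative thus costs $\min(t^{-1/2},a^{-1})$. The first claim
follows from $\int_0^1\min(t^{-1},a^{-2})\,dt\preceq1$.

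The four remaining estimates may be proved before symmetrization. The
first follows from
$$
\Bigl|\int b_1\cdot b_2\,d\sigma_3\Bigr|\le
C\eta\int\{b_1\}\{b_2\}[\sigma_3]
$$
and (d). The second follows from $\int b_1\cdot
v_f\,d\sigma_2=-Df[\nabla\cdot(b_1\sigma_2)]$ and (d).

For the third, write
$\alpha=Y*\alpha-\sum_\mu\partial_\mu(\partial_\mu Y*\alpha)$. By (b),
\begin{equation}\label{eq:vf}
|f(\nabla\cdot\alpha,\sigma_2,\ldots,\sigma_j)|\le
C\eta^{-1}\sN_2(f)\,|\alpha|_{s_1}\prod_{i\ge2}\|\sigma_i\|^*_{s_i}.
\end{equation}
Let $\sigma_0$ be the measure of integration, which is either Lebesgue
measure or one of the arguments. By symmetry we may assume that the
argument with exponent $1$ does not occur in $v_g$. Then (\ref{eq:vf})
for $g$, with $\alpha$ a point mass, bounds $\|v_g\|_{L^\infty}$. We
conclude by (\ref{eq:vf}) for $f$ with $\alpha=v_g\sigma_0$.

For the fourth we must estimate $\int\varphi\,d\sigma_0$, where
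$$
\varphi(x)=f(\partial_\mu\delta_x,\partial_\mu\delta_x,\sigma_3,\ldots).
$$
If $\sigma_0$ has exponent $1$, we use $\|\delta_x\|_s\le C\eta^{-3}$.
Otherwise divide $\T$ into unit cubes, and let $x_z$ maximize $|\varphi|$
in the cube $z$. With independent uniform signs $\xi_z$,
$$
\sum_z|\varphi(x_z)|=\E\,f\Bigl(\partial_\mu\sum_z\xi_z
\operatorname{sgn}\varphi(x_z)\delta_{x_z},\
\partial_\mu\sum_z\xi_z\delta_{x_z},\ \sigma_3,\ldots\Bigr).
$$
Both sums of point masses have $\|\cdot\|_\infty\le C\eta^{-3}$. This
proves the estimate, since
$|\int\varphi\,d\sigma_0|\le C|\sigma_0|_\infty\sum_z|\varphi(x_z)|$.
\end{proof}

We now define $f_0=0$ and
\begin{equation}\label{eq:iteration}
f_{j+1}=\Omega^{-1}\bigl(\cR(f_j)-\cR(f_j)(0)\bigr).
\end{equation}
From here on $f=f_M$ with $M=50(J+1)$. Put
$$
\Pi_L(h)=\eps_{0,L}+L^{-3}\int\tau_f\big|_{\sigma=0}\,dx .
$$
This is a polynomial in $h$. Its degree is bounded in terms of $J$, and
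its coefficients depend only on $L$ and $J$.

\begin{prop}\label{prop:small}
Let $\sigma$ be a neutral measure with $\|\sigma\|^*_\infty\preceq1$.
Then
\begin{equation}\label{eq:const}
|\cL(\sigma)-hL^3\Pi_L(h)|\le Ch^{J+1}L^3 ,
\end{equation}
and, for $|\beta|=1,2$,
\begin{equation}\label{eq:fbounds}
\begin{gathered}
|Df(\sigma)[\partial^\beta\alpha]|\preceq\eta^3\|\alpha\|_1,\qquad
\|v_f\|_{L^\infty}\preceq\eta^2,\\
|D^2f(\sigma)[\nabla\delta_x,\nabla\delta_y]|\preceq\eta^{-3}.
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Lemma~\ref{lem:poly} gives $\sN_2(f_1)\preceq\eta^3$ and
\begin{multline*}
\sN_0\bigl(\cR(f_j)-\cR(f_{j-1})\bigr)\\
\le C\bigl(\eta+\eta^{-2}\sN_2(f_j+f_{j-1})+h\eta^{-6}\bigr)
\sN_2(f_j-f_{j-1}).
\end{multline*}
By induction, $\sN_2(f_j)\preceq\eta^3$ and
$\sN_2(f_j-f_{j-1})\preceq\eta^{j+2}$ for $j\le M$. The first bound
implies (\ref{eq:fbounds}), by (\ref{eq:vf}) and
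Lemma~\ref{lem:norms}(b). By (\ref{eq:HJ}), $\cL-hL^3\Pi_L(h)$ is the
non-constant part of $\cR(f_M)-\cR(f_{M-1})$, so it has
$\sN_0\preceq\eta^{M+3}=\eta^3h^{J+1}$. Finally,
$\|\sigma\|_1^*\le L^3\|\sigma\|^*_\infty$.
\end{proof}

\section{The upper bound}\label{sec:upper}

In this section we prove that, under (\ref{eq:range}),
\begin{equation}\label{eq:upper}
L^{-3}E\le\Pi_L(h)+Ch^J .
\end{equation}
For neutral $\sigma$ and $t_0=\eta^{20}$ let
\begin{gather*}
X_t(z)=\eta^{-1}\bigl(\|\phi_ze^{-t\omega}\sigma\|_K^2
+\|\phi_ze^{-t\omega}\cE\|_K^2\bigr)^{1/2},\\
\cV(\sigma)=\int_{t_0}^\infty\|X_t\|_{L^{2p}}^{2p}\,dt .
\end{gather*}
Each $X_t(z)$ is a Hilbert seminorm of $\sigma$, and $\cV$ is a smooth
symmetric function of the configuration. Our trial function is
$$
\Psi=g\,e^{-U/h},\qquad g=(1-\cV)_+ .
$$
The choice of $p$ ensures that $t_0^{-1/2p}\le\ell$ and
$L^{3/2p}\le\ell$.

We first check that $\Psi\ne0$. Cut $\T$ into slabs, the slabs into bars,
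and the bars into boxes, so as to obtain $N$ boxes of volume $h$ and
diameter at most $Ch^{1/3}$. Place one particle in each box. Transport
along straight segments gives $\sigma=\nabla\cdot\alpha$ with
$|\alpha|_\infty\le Ch^{1/3}$. By Lemma~\ref{lem:norms}(b) and (f), for
$t\geq t_0$,
$$
\|X_t\|_{L^{2p}}\preceq t_0^{-1/2}\eta^{-3}h^{1/3}e^{-t/3}
\le\eta^3e^{-t/3}.
$$
Hence $\cV<1$ for this configuration.

Next we show that, for configurations,
\begin{equation}\label{eq:support}
\cV\le1\quad\text{implies}\quad\|\sigma\|^*_\infty\le C\ell .
\end{equation}
From $|\sigma|\le\sigma+2$, (\ref{eq:kappa0}), and (\ref{eq:K}) we get
\begin{equation}\label{eq:mass}
\bigl\|\phi_z|\sigma|\bigr\|_K+\bigl\|\phi_z|\cE|\bigr\|_K\le
C(1+\eta\|X_0\|_{L^\infty}).
\end{equation}
If $\cV\le1$, Lemma~\ref{lem:norms}(a) gives a $t\in[t_0,2t_0]$ with
$\|X_t\|_{L^\infty}\le C\|X_t\|_{L^{2p}}\le C\ell$. The bounds on $K$ and
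$\nabla K$ imply $\|\phi_z(\delta_x-\delta_y)\|_K\le Cr^{-1}|x-y|^{1/2}$.
With the description of $e^{-t\omega}$ for $t\le1$ in the proof of (f),
it follows that
$$
\|\phi_z(1-e^{-t\omega})\alpha\|_K\le Cr^{-1}t^{1/4}|\alpha|_\infty
\le C\eta|\alpha|_\infty .
$$
We apply this to $\sigma$ and $\cE$ and use (\ref{eq:mass}). The result
is
$$
\|X_0\|_{L^\infty}\le C\ell+C(1+\eta\|X_0\|_{L^\infty}).
$$
Thus $\|X_0\|_{L^\infty}\le C\ell$, which with (\ref{eq:mass}) proves
(\ref{eq:support}).

It remains to estimate the kinetic energy of $g$. The operator
$\cG=\sum_i(\Delta_i-2h^{-1}\nabla_iU\cdot\nabla_i)$ is symmetric with
respect to the weight $e^{-2U/h}$. The chain rule gives
\begin{equation}\label{eq:GV}
\cG\cV=-D\cV[\omega\sigma]+2D\cV[\nabla\cdot\alpha]+h\int\tau_\cV\,dm,
\qquad\alpha=b\sigma+v_fm .
\end{equation}
Assume that $\cV\le1$, and put $y=\|X_{t_0}\|_{L^{2p}}$. The first term
in (\ref{eq:GV}) equals $-y^{2p}$. The $L^1$ bound on the kernel of
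$e^{-t\omega}$ gives $\|X_t\|_{L^{2p}}\le Ce^{-t/2}y$ for $t\ge t_0$. In
particular $\cV\le C_0y^{2p}$ for some constant $C_0$.

By (\ref{eq:support}), (\ref{eq:fbounds}), and Lemma~\ref{lem:norms}(d),
we have $\|b\sigma\|_\infty\preceq\eta$ and
$[v_fm](z)\le C\eta^{-1}\|v_f\|_{L^\infty}\|\phi_zm\|_K\preceq\eta$.
H\"older's inequality and (f) now give
$$
|D\cV[\nabla\cdot\alpha]|\le C\int_{t_0}^\infty\|X_t\|_{L^{2p}}^{2p-1}
L^{3/2p}\|e^{-t\omega}\nabla\cdot\alpha\|_\infty^*\,dt
\preceq\eta\,y^{2p-1}.
$$
Let $X_t^\mu$ denote $X_t$ evaluated at $\partial_\mu\delta_0$. Then
$$
|\tau_\cV(x)|\le C\sum_\mu\int_{t_0}^\infty\!\!\int
X_t(z)^{2p-2}X^\mu_t(z-x)^2\,dz\,dt .
$$
By (a), (b), and (f),
$$
\int X^\mu_t(z-x)^2dm(x)\le C|m|_\infty\|X^\mu_t\|_{L^1}^2
\preceq\eta^{-6}t^{-1}e^{-2t/3}.
$$
Since $\int X_t^{2p-2}\le CL^{3/p}y^{2p-2}$, the last term in
(\ref{eq:GV}) is $\preceq h\eta^{-6}y^{2p-2}$. Altogether, on
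$\{\cV\le1\}$ and for small $h$,
$$
\cG\cV\le-y^{2p}+C\ell^{-1}(y^{2p-1}+y^{2p-2})\le\frac{1-\cV}{2C_0}.
$$
Integrating by parts we obtain
$$
\int|\nabla g|^2e^{-2U/h}=\int g\,(\cG\cV)\,e^{-2U/h}\le
\frac{\|\Psi\|^2}{2C_0}.
$$
Finally,
$(\Psi,H\Psi)=\int|\nabla g|^2e^{-2U/h}+h^{-1}\int\cL\,\Psi^2$. By
(\ref{eq:support}) the estimate (\ref{eq:const}) holds on the support of
$\Psi$. Since $L^{-3}\le h^J$, this proves (\ref{eq:upper}).

\section{The lower bound}\label{sec:lower}

We now prove that, under (\ref{eq:range}),
\begin{equation}\label{eq:lower}
L^{-3}E\ge\Pi_L(h)-Ch^J .
\end{equation}
Let $V$ be the potential energy in $H$, and let $(F_1,\ldots,F_N)$ be a
Lipschitz vector field on $\T^N$. Expanding
$\sum_i\|(\nabla_i+F_i)\Psi\|^2\ge0$ gives
\begin{equation}\label{eq:barta}
H\ge V+\sum_i\bigl(\nabla_i\cdot F_i-|F_i|^2\bigr).
\end{equation}
We shall bound the right side from below at almost every configuration.

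\subsection{The choice of vector field}

Let $w(x)=c\ell^{-3}(1+|x/\ell|^2)^{-2}$, normalized by
$\int_{\R^3}w=1$. Given a configuration, define
\begin{gather*}
q(z)=\ell^{-1}+\eta^{-2}\bigl(\|\phi_z\sigma\|_K^2
+\|\phi_zb\|_{L^2}^2\bigr),\qquad W=w*q,\\
\theta=\frac1{1+W^p},\qquad\zeta=1-\theta,\qquad
\cB=\int\zeta\,(1+q)\,dz .
\end{gather*}
We have $|\partial^\beta w|\le C_\beta\ell^{-|\beta|}w$ and
$w(x+y)\le(1+|y|/\ell)^4w(x)$. Hence each of the functions
$g=\theta,\zeta,\zeta^{\pm1/2}$ satisfies
\begin{equation}\label{eq:slow}
|\partial^\beta g|\le C_\beta\ell^{-|\beta|}g,\qquad
g(x+y)\le(1+|y|/\ell)^{4p}g(x).
\end{equation}
In particular $\{g\}\le Cg$ and $\{\nabla g\}\le C\ell^{-1}g$. Also, a
factor $g$ may be moved through $\cA$ at the price of changing the
kernel.

Since $|\sigma|\le\sigma+2$, we have $[\sigma]\le C\sqrt{1+q}$. Next,
$\cE=b+\kappa*\sigma$ with $\kappa=\nabla G-\nabla G*\chi$. By Newton's
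theorem $|\kappa(x)|\le|x|^{-2}\int_{|y|>|x|}|\chi|$, and clearly
$[b]\le C\sqrt q$. Lemma~\ref{lem:norms}(a) and (d) therefore give
$$
\Xi:=1+[\sigma]+[\cE]+\eta^{-1}\{b\}+\phi*m\le\cA\sqrt{1+q}.
$$
As $\cA q\le C\ell^3W$ and $\theta W\le1$, we conclude that
\begin{equation}\label{eq:Xi}
\theta\,\Xi^2\preceq1,\qquad\int\zeta\,\Xi^2\le C\cB .
\end{equation}

We split $\sigma=\ts+\sigma'$ into the neutral measures
$$
\ts=-\nabla\cdot(\theta\cE)=\theta\sigma-\nabla\theta\cdot\cE,\qquad
\sigma'=-\nabla\cdot(\zeta\cE)=\zeta\sigma-\nabla\zeta\cdot\cE .
$$
By (\ref{eq:Xi}) and Lemma~\ref{lem:norms}(e),
\begin{equation}\label{eq:split}
\|\ts\|^*_\infty\preceq1,\qquad\|\sigma'\|_1^*\preceq\cB .
\end{equation}
Thus Proposition~\ref{prop:small} applies to $\ts$ for \emph{every}
configuration. Let $\tilde m,\tilde b,\tilde v,\tilde\tau$ denote
$m,b,v_f,\tau_f$ evaluated at $\ts$. We choose
$$
F_i=\theta(x_i)\,(b+\tilde v)(x_i).
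$$
This is a Lipschitz function of the configuration.

Below, $\nabla_i=(\partial_{i\mu})_\mu$ applied to $q$, $\zeta$, or
$\sigma'$ is the derivative with respect to the position of particle $i$,
with the spatial argument held fixed. We have
$\partial_{i\mu}\ts=-h\partial_\mu\delta_{x_i}-\partial_{i\mu}\sigma'$.
Using (\ref{eq:L}) and (\ref{eq:Gsplit}) we find the identity
\begin{equation}\label{eq:identity}
hV+h\sum_i\bigl(\nabla_i\cdot F_i-|F_i|^2\bigr)=\cL(\ts)+\cQ+\cD+\cT,
\end{equation}
where
\begin{align*}
\cQ={}&\int\zeta\,(\chi*\sigma)\,d\sigma-h\chi_L(0)\int\zeta\,dm\\
&+\int(1-\theta^2)|b|^2dx-\int\nabla\zeta\cdot b\,d\sigma,\\
\cD={}&Df(\ts)\bigl[\Delta(\sigma'-\zeta\sigma)
+\nabla\cdot(\sigma\nabla\zeta)\bigr]
-\Bigl(\int|\theta b|^2d\sigma-\int|\tilde b|^2d\ts\Bigr)\\
&-2\int\tilde v\cdot(\theta^2b\,dm-\tilde b\,d\tilde m)
-\int|\tilde v|^2(\theta^2dm-d\tilde m)\\
&+h\int\tilde\tau\,(\theta\,dm-d\tilde m),\\
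\cT={}&-h\sum_i(\nabla_i\zeta)(x_i)\cdot(b+\tilde v)(x_i)\\
&+h\sum_{i,\mu}\theta(x_i)D^2f(\ts)[\partial_\mu\delta_{x_i},
\partial_{i\mu}\sigma'] .
\end{align*}

\subsection{The Coulomb energy of large fluctuations}

We claim that
\begin{equation}\label{eq:Q}
\cQ\ge c\eta^2\int\zeta q-C\eta^2\ell^{-1}\cB .
\end{equation}
The last term of $\cQ$ has modulus at most
$C\eta\int\{\nabla\zeta\}\{b\}[\sigma]\le C\eta^2\ell^{-1}\cB$. The third
term is at least $\int\zeta|b|^2\ge
c\int\zeta(z)\|\phi_zb\|^2_{L^2}\,dz$.

For the first two terms we write $\chi=\chi^{\rm s}+\varrho_a*K'$, where
$$
\chi^{\rm s}=\varrho_a*\frac{e^{-|x|/r}}{4\pi|x|},\qquad
\hat K'=\hat\chi^0-\frac1{k^2+r^{-2}} .
$$
By (\ref{eq:riccati}), $\hat K'=(1-r^2)\hat K+\hat
Y\hat\chi^0(1-\hat\chi^0)$, and so $\frac12\hat K\le\hat K'\le C\hat K$.

The kernel $\chi^{\rm s}$ is non-negative and has integral $r^2$. We drop
its contribution from pairs of distinct particles. By (\ref{eq:slow}) the
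terms involving the background are at least $-Cr^2\int\zeta\,dm$. The
diagonal terms compensate $-h\chi_L(0)\int\zeta\,dm$, up to a loss of at
most $Chr^{-1}\int\zeta\,dm$. Here $\int\zeta\,dm\le C\cB$.

The periodization of $\varrho_a*K'-K'$ is bounded by
$$
CL^{-3}\sum_k\hat K(k)\min(1,a^2k^2)\le Car^{-2}.
$$
Thus replacing $\varrho_a*K'$ by $K'$ costs at most $Car^{-2}L^3\cB$. The
first two terms of $\cQ$ are therefore at least
$\int\zeta\,(K'*\sigma)\,d\sigma-C\eta^3\cB$.

If $\alpha$ and $\alpha'$ are supported in unit balls around $y$ and
$y'$, then for every $j$
$$
\Bigl|\int K'*\alpha'\,d\alpha\Bigr|\le
C_j(1+|y-y'|)^{-j}\|\alpha\|_K\|\alpha'\|_K .
$$
For $|y-y'|\le4$ this follows from $\hat K'\le C\hat K$. Otherwise it
follows from the rapid decrease of $K'$ and its derivatives on $|x|\ge1$,
which is uniform in $r$. We insert $\sigma=\int\phi_y\sigma\,dy$ twice in
each of
$$
\int\zeta\,(K'*\sigma)\,d\sigma\qquad\text{and}\qquad
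\int\zeta^{1/2}K'*(\zeta^{1/2}\sigma)\,d\sigma .
$$
The two integrands coincide if $\zeta$ is replaced everywhere by
$\zeta(y)$. By (\ref{eq:K}) and (\ref{eq:slow}), the two expressions thus
differ by at most
$\ell^{-1}\eta^2\int\zeta\sqrt q\,\cA\sqrt q\le C\ell^{-1}\eta^2\cB$.

Finally, $\int\|\phi_z\alpha\|_K^2\,dz\le C\int K*\alpha\,d\alpha$ for
measures on $\T$. This follows by duality from
$\|\int\phi_zg_z\,dz\|_{H^j}^2\le C\int\|g_z\|^2_{H^j}dz$, $j=1,2$. Hence
$$
\int\zeta^{1/2}K'*(\zeta^{1/2}\sigma)\,d\sigma\ge
c\int\|\phi_z\zeta^{1/2}\sigma\|_K^2\,dz\ge
c\int\zeta(z)\|\phi_z\sigma\|_K^2\,dz .
$$
Collecting the terms we obtain (\ref{eq:Q}).

\subsection{The error terms}

We next show that
\begin{equation}\label{eq:DT}
|\cD|+|\cT|\preceq\eta^3\cB .
\end{equation}
We use (\ref{eq:fbounds}), (\ref{eq:Xi}), and (\ref{eq:split})
throughout. They immediately bound the first term of $\cD$.

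Let $b'=\theta b-\tilde b=\nabla u_L*\sigma'-\zeta b$. By
Lemma~\ref{lem:norms}(d), $\int\{b'\}\preceq\eta\cB$ and $\{\theta
b\}+\{\tilde b\}\preceq\eta$. The parenthesis in $\cD$ equals
$$
\int|\theta b|^2d\sigma'+\int b'\cdot(\theta b+\tilde b)\,d\ts ,
$$
and has modulus $\preceq\eta^3\cB$ by Lemma~\ref{lem:norms}(b). The
measures $\theta m-\tilde m=\sigma'-\zeta m$ and $\theta^2m-\tilde m$
have total variation $\preceq\cB$. The measure
$$
\theta^2bm-\tilde b\tilde m=\theta b(\theta m-\tilde m)+b'\tilde m
$$
has total variation $\preceq\eta\cB$. Since $|\tilde v|\preceq\eta^2$ and
$h|\tilde\tau|\preceq h\eta^{-3}$, we get $|\cD|\preceq\eta^3\cB$.

We turn to $\cT$. Let $\Gamma(x)=(1+|x|)^{-3}$, where $|x|$ is the
distance to $0$ in $\T$. Then $\int\Gamma\preceq1$. We have
\begin{align*}
\bigl|\nabla_i\|\phi_z\sigma\|_K^2\bigr|&\le
Chr^{-2}(\phi*|\sigma|)(z)\,1_{|z-x_i|\le1},\\
\bigl|\nabla_i\|\phi_zb\|_{L^2}^2\bigr|&\le
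Ch\|\phi_zb\|_{L^2}\,\Gamma(z-x_i).
\end{align*}
The first bound uses $|\nabla K|\le Cr^{-2}$. The second uses
$\|\phi_z\nabla^2G_L*\chi\|_{L^2}\le C\Gamma(z)$, which holds because the
local $L^2$ norms of $\chi$ decrease rapidly. Since $q\ge\ell^{-1}$, it
follows that $|\nabla_iq(z)|\preceq h\eta^{-10}q(z)\Gamma(z-x_i)$. Hence
\begin{equation}\label{eq:dzeta}
|\nabla_i\zeta(y)|\preceq h\eta^{-10}\zeta(y)\theta(y)\,\pi(y,x_i),
\end{equation}
where
$$
\pi(y,x)=\frac1{W(y)}\int_{\R^3} w(y-z)q(z)\Gamma(z-x)\,dz .
$$
For each $y$ this is an average of translates of $\Gamma$. So $\pi\le1$,
and $\int\pi(y,x)\theta(x)\,dm(x)\preceq1$ because
$|\theta m|_\infty\preceq1$. By (\ref{eq:dzeta}) the first term of $\cT$
has modulus $\preceq h\eta^{-10}\cB$.

For the second term put
$\Phi(y)=D^2f(\ts)[\partial_\mu\delta_{x_i},\delta_y]$. Then
$|\nabla\Phi|\preceq\eta^{-3}$. Since $\Phi$ contains only momenta
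$|k|\le C/a$, Bernstein's inequality gives
$|\nabla^2\Phi|\preceq a^{-1}\eta^{-3}$. We have
$$
D^2f(\ts)[\partial_\mu\delta_{x_i},\partial_{i\mu}\sigma']=
\int(\partial_{i\mu}\zeta)\,\cE\cdot\nabla\Phi
-h\bigl\langle\nabla\partial_\mu G_L(\cdot-x_i),\,
\zeta\nabla\Phi\bigr\rangle .
$$
By (\ref{eq:dzeta}) the integral contributes $\preceq
h\eta^{-13}\int\zeta|\cE|\preceq h\eta^{-13}\cB$ to $|\cT|$. The
distribution $\nabla\partial_\mu G_L$ is a multiple of $\delta$ plus a
principal value kernel bounded by $C|x|^{-3}$. On $|y-x_i|\le a$ we use
the Lipschitz bound on $\zeta\nabla\Phi$, and elsewhere we take absolute
values. The pairing is then $\preceq\eta^{-3}(\Gamma*\zeta)(x_i)$ in
modulus, and it contributes $\preceq h\eta^{-3}\cB$ to $|\cT|$. As
$h=\eta^{50}$, this proves (\ref{eq:DT}).

To finish the proof of (\ref{eq:lower}) we need the inequality
$\int\zeta W\le C\int\zeta q$. Let $\bar q(z)$ be the average of $q$ over
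$B(z,\ell)$. Then $\bar q\le CW$ and $W\le Cw*\bar q$. The function
$\Theta(t)=t^{p+1}/(1+t^p)$ is increasing, satisfies
$\Theta(2t)\le C\Theta(t)$, and is comparable to the convex function
$\int_0^t\min(1,x^p)\,dx$. By Jensen's inequality and (\ref{eq:slow}),
$$
\int\zeta W=\int\Theta(W)\le C\int\Theta(\bar q)\le C\int\zeta\bar q
\le C\int\zeta q .
$$
Combining this with (\ref{eq:Q}), (\ref{eq:DT}), and the choice of
$\gamma$, we find for small $h$
$$
\cQ+\cD+\cT\ge\eta^2\int\zeta\,(cW-C\ell^{-1}).
$$
The integrand is negative only where $W\le C/\ell$, and there $\zeta\le
W^p\le C\ell^{-p}\le Ch^{J+1}$. Hence $\cQ+\cD+\cT\ge-Ch^{J+1}L^3$. Now
(\ref{eq:lower}) follows from (\ref{eq:barta}), (\ref{eq:identity}), and
(\ref{eq:const}) applied to $\ts$.

\section{The asymptotic series}\label{sec:series}

By Proposition~\ref{prop:torus}, (\ref{eq:upper}), and (\ref{eq:lower}),
\begin{equation}\label{eq:approx}
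|\eps(h)-\Pi_L(h)|\le Ch^J
\end{equation}
whenever $h$ is small, (\ref{eq:range}) holds, and $L^3/h$ is an integer.
We shall see that this forces the coefficients of $\Pi_L$ to converge.

Take $L=L_j=2^{4(J+1)(j+2)}$ with $j$ large. Then (\ref{eq:range}) holds
on the interval $[2^{-j-2},2^{-j}]$. The admissible $h$ form a grid of
spacing at most $L^{-3}$ which contains the endpoints. On this grid
$|\Pi_L|\le C2^j$. Since the degree is bounded, $|\Pi_L'|\le C4^j$ on the
interval. Scaling to unit density shows that $h^{1/3}\eps(h)$ is the
energy density of a gas with fixed interaction and kinetic energy
$-h^{-4/3}\sum_i\Delta_i$. It is therefore monotone in $h$, and
(\ref{eq:approx}) extends to the whole interval.

Consequently $\Pi_{L_{j+1}}-\Pi_{L_j}=O(2^{-jJ})$ on
$[2^{-j-2},2^{-j-1}]$. Let $\eps_{i,L}$ be the coefficient of $h^i$ in
$\Pi_L$. The equivalence of norms on polynomials of bounded degree gives
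$$
|\eps_{i,L_{j+1}}-\eps_{i,L_j}|\le C2^{-j(J-i)} .
$$
For $i<J$ there is thus a limit $\eps_i$, with
$\eps_{i,L_j}-\eps_i=O(2^{-j(J-i)})$. For $i\ge J$ we have
$\eps_{i,L_j}=O(j2^{j(i-J)})$. Inserting this in (\ref{eq:approx}) gives
$$
\eps(h)=\sum_{i<J}\eps_ih^i+O(h^J|\log h|).
$$
Asymptotic coefficients are unique, so the $\eps_i$ do not depend on $J$.
The same statement for $J+1$ removes the logarithm. By
(\ref{eq:scaling}) this is the expansion in Theorem~\ref{thm:main}.

\subsection{The first two coefficients}

The Riemann sums $\eps_{0,L}$ converge to
$-(2\pi^2)^{-1}\int_0^\infty\hat\chi^0(k)^2\,dk$. For $k=2^{1/4}x$ we have
$\hat\chi^0(k)^2=1+x^4-x^2\sqrt{x^4+2}$. Hence
$\frac12(4\pi)^{5/4}\eps_0=-I_0$.

By (\ref{eq:scaling}), $I_1=8\pi^2\eps_1$. To find $\eps_{1,L}$, give
$\sigma$ weight one and $h$ weight two. After three steps of
(\ref{eq:iteration}) the terms of weight at most four no longer change.
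They are $f^{(3)}+f^{(4)}+hf^{(2)}$, where $f^{(j)}$ has degree $j$.
Writing $v_j,\tau_j$ for $v_{f^{(j)}},\tau_{f^{(j)}}$, we have
\begin{gather*}
\Omega f^{(3)}=-\int|b|^2d\sigma,\qquad
\Omega f^{(4)}=-2\int b\cdot v_3\,d\sigma-\int|v_3|^2dx,\\
\Omega f^{(2)}=\int\tau_4\,dx+\int\tau_3\,d\sigma,\qquad
L^3\eps_{1,L}=\int\tau_2\,dx .
\end{gather*}
Write $\sigma=L^{-3/2}\sum_{k\ne0}\sigma_ke^{ikx}$. Let $\E$ be the
translation invariant Gaussian expectation with
$\E|\sigma_k|^2=S(k):=k^2/\omega(k)$. Gaussian integration by parts gives
$\E\,\Omega g=\E\int\tau_g\,dx$ for every polynomial $g$. Therefore
\begin{equation}\label{eq:e1}
L^3\eps_{1,L}=\E\Bigl(\int\tau_3\,d\sigma-2\int b\cdot v_3\,d\sigma
-\int|v_3|^2dx\Bigr).
\end{equation}

We use the notation (\ref{eq:symbols}), for the moment with
$\omega_j=\omega(k_j)$, so that $u_j=\hat u(k_j)$ and $2u_jS_j=1-S_j$. Put
$\bar\omega=\omega_1+\omega_2+\omega_3$ and $B=2A/\bar\omega$. Sums run
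over non-zero momenta with $k_1+k_2+k_3=0$. Then
$f^{(3)}=\frac16L^{-3/2}\sum B\sigma_{k_1}\sigma_{k_2}\sigma_{k_3}$, and
Wick's rule gives
\begin{align*}
\E\int\tau_3\,d\sigma&=-L^{-3}\sum k_1\cdot k_2\,BS_3,\\
\E\int b\cdot v_3\,d\sigma&=-L^{-3}\sum k_1\cdot k_2\,Bu_2S_2S_3,\\
\E\int|v_3|^2dx&=\tfrac12L^{-3}\sum k_1^2B^2S_2S_3 .
\end{align*}
The first two terms of (\ref{eq:e1}) add up to $-L^{-3}\sum k_1\cdot
k_2\,BS_2S_3$. By symmetry, $-k_1\cdot k_2$ may be replaced there by
$\frac12k_1^2=\frac12\omega_1S_1$. Symmetrizing once more,
\begin{align*}
\eps_{1,L}&=\frac1{6L^6}\sum S_1S_2S_3\,\bar\omega\,(B-B^2)\\
&=\frac1{3L^6}\sum S_1S_2S_3\Bigl(A-\frac{2A^2}{\bar\omega}\Bigr).
\end{align*}
In the term linear in $A$ we now admit zero momenta, with $S(0)=0$. Since
$\sum_kk(1-S(k))=0$ and $\sum_{i<j}k_i\cdot k_j=-\frac12\sum_jk_j^2$,
\begin{align*}
\tfrac13\sum S_1S_2S_3A&=\tfrac14\sum k_2\cdot k_3\,(S_1-1)(1-S_2)(1-S_3)\\
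&=\tfrac1{24}\sum(k_1^2+k_2^2+k_3^2)\prod_j(1-S_j).
\end{align*}
Uniformly in $a$ we have $1-S\le C(1+|k|)^{-4}$ and $k^2\hat u^2S\le
C(1+|k|)^{-6}$. The two largest momenta are always comparable. Hence the
last summand and $S_1S_2S_3A^2/\bar\omega$ are both bounded by
$C\sum_{i<j}(1+|k_i|)^{-4}(1+|k_j|)^{-4}$. We may thus let $L\to\infty$
by dominated convergence. Since $\prod_j(1-S_j)=8\prod_jS_ju_j$ and
$8\pi^2/(3(2\pi)^6)=1/(24\pi^4)$, we obtain (\ref{eq:I1}).

It remains to see that $I_1>0$. Let $x_j=k_j^2u_j\in(0,1)$, so that
$k_j^2=x_j^{-1}-x_j$ by (\ref{eq:riccati}). By the Cauchy--Schwarz
inequality,
$$
A^2\le u_1u_2u_3\sum_jk_j^2\
\Bigl(\frac{x_2x_3}{x_1}+\frac{x_1x_3}{x_2}+\frac{x_1x_2}{x_3}\Bigr).
$$
We claim that the last factor is at most $3$. Let $x_1$ be the smallest
of the $x_j$, and put $x=x_2x_3$ and $y=x/x_1$. If $y\le1$, all three
terms are at most one. If $y>1$, we use
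$k_1^2\le2(k_2^2+k_3^2)\le2(x^{-1}-x)$, where the second step is the
superadditivity of $\sinh$. It gives $x_1^{-1}=k_1^2+x_1<2/x$, that is,
$y<2$. The factor is then at most $y+2/y\le3$. Since $\bar\omega>6$, the
integrand in (\ref{eq:I1}) is positive. This completes the proof of
Theorem~\ref{thm:main}.

\appendix
\section{Comparison with the periodic gas}\label{sec:appendix}

We prove Proposition~\ref{prop:torus}. Put $n=1/h\ge1$ and
$\cC_v(\nu)=\iint_{x\ne y}v(x-y)\,d\nu\,d\nu$. Let $E_L(N')$ be the
ground state energy of $-\sum\Delta_i+h\sum_{i\ne j}G_L(x_i-x_j)$ for
$N'$ particles on $\T$. The main step is to show that
\begin{equation}\label{eq:periodic}
|\eps(h)-L^{-3}E_L(N)|\le CnL^{-1/4}.
\end{equation}

We use Onsager's splitting $G=G'+G''$, where $G'$ is the interaction of
two uniformly charged spheres of a small fixed diameter $c_0$. Then $G'$
is continuous and positive definite, while $G''\ge0$ is supported in
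$|x|\le c_0$. The splitting gives
\begin{equation}\label{eq:onsager}
\sum_{i\ne j}G_L(x_i-x_j)\ge-CN'(1+N'/L^3).
\end{equation}
With the constant trial function we get $-CN\le E_L(N)\le0$.

\medskip\noindent\emph{The energy of a simplex.}
A finite point process $P$ is given by symmetric densities $P_j\geq0$ on
$\R^{3j}$, $j\ge0$, of total mass one. Let $\rho_P$ be its one-particle
density. Put $T(P)=\sum_j\|\nabla\sqrt{P_j}\|^2_{L^2}$ and
$$
\cF(P)=T(P)+h\Bigl(\E\sum_{i\ne j}G(x_i-x_j)-\cC_G(\rho_P)\Bigr).
$$
The functional $T$ is convex and homogeneous. Hence $T$ and $\cF$ are
subadditive under the superposition of independent processes.

Let $R=L/\lceil L^{3/4}\rceil$ and
$\triangle=\{y\in\R^3:0<y_1<y_2<y_3<R\}$. Six congruent copies of
$\triangle$ tile a cube of side $R$. Let $g=1_\triangle*\phi$. Since
$g\ge0$ has bounded second derivatives, $|\nabla g|^2\le Cg$, and so
$\int|\nabla\sqrt g|^2\le CR^2$. Define
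$$
F=|\triangle|^{-1}\inf\{\cF(P):\rho_P=ng\}.
$$
Onsager's splitting shows that $F>-\infty$, and the Poisson process gives
$F\le Cn/R$. We compare both energies in (\ref{eq:periodic}) with $F$.

\medskip\noindent\emph{Cutting out a simplex.}
Let $\psi_0(x)$ be the average over rotations of
$|\triangle\cap(\triangle+x)|/|\triangle|$. The intersection is a simplex
similar to $\triangle$. Hence, as in \cite{GS}, $\psi_0$ is an average of
functions $(1-|x|/l)_+^3$ with $cR\le l\le CR$. The Fourier transform of
$(1-\psi_0)G$ is $k^{-2}\int_0^\infty(-\psi_0'(t))\cos(|k|t)\,dt$. It is
non-negative because $-\psi_0'$ is convex and decreasing.

Let $\psi=\psi_0*\phi*\phi$. The function $\psi_0-\psi$ is positive
definite, has Lipschitz constant at most $C/R$, and its value at $0$ is
comparable to $1/R$. It is thus non-negative on $|x|\le c_0$ if $c_0$ is
small. We write $(1-\psi)G=v'+v''$, with
$$
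v'=(1-\psi_0)G+(\psi_0-\psi)G',\qquad v''=(\psi_0-\psi)G''.
$$
Here $v'$ is positive definite with $v'(0)\le C/R$, and $v''\ge0$ with
$\int v''\le C/R$. Moreover $\psi G\ge0$ has compact support. For
$\nu=\sum\delta_{x_i}-n1_\Lambda$ in a large neutral cube it follows that
\begin{multline}\label{eq:GS}
\cC_G(\nu)\ge\cC_{\psi G}(\nu)-\frac{Cn^2|\Lambda|}R\\
\ge\sum_{i\ne j}(\psi G)(x_i-x_j)
-n^2|\Lambda|\Bigl(\int\psi G+\frac CR+o(1)\Bigr).
\end{multline}
The same bound holds on $\T$ for $\sum_{i\ne j}G_L$, with $\psi G$
periodized and without the $o(1)$. Indeed, $G_L$ minus the periodization
of $\psi G+v''$ has Fourier coefficients $\hat v'(k)\ge0$ for $k\ne0$,
and its value at the origin is $v'(0)+O(1/L)$.

Let $\Psi\ge0$ be the Dirichlet or the periodic ground state, and sample
the particles from $\Psi^2$. Let $\Lambda^+$ be the $3R$-neighborhood of
$\Lambda$ in the first case and $\T$ in the second. Choose a rotation $O$
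and a point $y\in\Lambda^+$ uniformly at random. Move each particle to
$x_i'=O(x_i-y)$ and keep it, independently, with probability $g(x_i')$.
The resulting process has density $n'g$, where
$n'=n|\Lambda|/|\Lambda^+|$. Its expected pair energy is
$|\triangle||\Lambda^+|^{-1}\E\sum_{i\neq j}(\psi G)(x_i-x_j)$, and
$\cC_G(g)=|\triangle|\int\psi G$. By convexity its kinetic energy is at
most the average over $O$ and $y$ of
$\sum_i\|\nabla_i(g(x_i')^{1/2}\Psi)\|^2$. The cross terms vanish on
integration over $y$, so this average is at most
$$
|\triangle||\Lambda^+|^{-1}\bigl(\|\nabla\Psi\|^2+Cn|\Lambda|/R\bigr).
$$
In the Dirichlet case we add an independent Poisson process of density
$(n-n')g$ and let $|\Lambda|\to\infty$. By (\ref{eq:GS}),
\begin{equation}\label{eq:cut}
F\le\min\{\eps(h),L^{-3}E_L(N)\}+Cn/R .
\end{equation}

\medskip\noindent\emph{Tiling the torus.}
Choose $P$ with $\rho_P=ng$ and $\cF(P)\le|\triangle|F'$, where
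$F'=F+1/R$. Its expected pair energy is at most $Cn^2R^5$. Since
$G\ge c/R$ between points of the support of $g$, the second moment of its
particle number is at most $Cn^2R^6$.

Tile $\T$ by copies of $\triangle$ and superpose independent copies of
$P$. The total density is exactly $n$. The total particle number $\cN$
has mean $N$ and variance at most $Cn^2R^3L^3$. Since $G_L$ has mean zero
and $G_L-G=O(1/L)$ within a tile,
$$
\E\,E_L(\cN)\le L^3(F'+CnR^3/L).
$$
Adding a particle in the constant state shows that $E_L$ is
non-increasing. For $N'>N$ we sum the $N'$ Hamiltonians obtained by
omitting one particle. The sum is $N'-1$ times the full Hamiltonian,
minus the interaction. By (\ref{eq:onsager}),
$$
E_L(N')/N'\ge E_L(N'-1)/(N'-1)-C/N.
$$
Thus, for all $N'$,
$$
E_L(N')\ge E_L(N)-C|N'-N|-C(N'-N)^2/N .
$$
Taking expectations gives
\begin{equation}\label{eq:tile}
L^{-3}E_L(N)\le F'+CnR^3/L .
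\end{equation}

\medskip\noindent\emph{Tiling a cube.}
We now fix $h$, $R$, and $P$, allow constants to depend on them, and let
the neutral cube $\Lambda$ grow. Let $\Lambda'$ be a concentric cube whose
side is a multiple of $R$, at distance between $R$ and $2R$ from
$\partial\Lambda$. Fill $\Lambda'$ with independent copies of $P$ as
above. Divide $\Lambda\setminus\Lambda'$ into boxes with sides in
$[R,2R]$. Let $\rho_{\rm s}$ be a sum of squares of smooth bumps, one
inside each box, with mass $n$ times the volume of the box.

Put $\nu=\sum\delta_{x_i}+\rho_{\rm s}-n1_\Lambda$. Its mean,
$$
n(1_{\Lambda'}*\phi-1_{\Lambda'})
+(\rho_{\rm s}-n1_{\Lambda\setminus\Lambda'}),
$$
is the divergence of a bounded vector field supported within distance
$3R$ of $\partial\Lambda$. Hence $\cC_G(\E\nu)=o(|\Lambda|)$, and
\begin{equation}\label{eq:box}
T+h\,\E\,\cC_G(\nu)\le(F'+o(1))|\Lambda| .
\end{equation}
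Onsager's splitting gives
$\cC_G(\nu)\ge\int G'*\nu\,d\nu-C(\cN+|\Lambda|)$, and $\cN$ has variance
$O(|\Lambda|)$. By Chebyshev's inequality, (\ref{eq:box}) therefore also
holds conditionally on some value of $\cN$ with
$|\cN-n|\Lambda'||\le|\Lambda|^{3/5}$. For that value
$\E\int G'*\nu\,d\nu=O(|\Lambda|)$.

We add $n|\Lambda|-\cN$ independent particles with law proportional to
$\rho_{\rm s}$. Their density is $(1+t)\rho_{\rm s}$ with $t=o(1)$. Their
kinetic energy is $o(|\Lambda|)$, and their pair energy is at most
$\cC_G((1+t)\rho_{\rm s})$. Since $\cC_G(\rho_{\rm s})=O(|\Lambda|)$, the
extra charge $t\rho_{\rm s}$ changes the energy by $o(|\Lambda|)$. Here we
use the Cauchy--Schwarz inequality for $G'$ and the boundedness of
$G''*\rho_{\rm s}$. The square root of the resulting symmetric density is
a neutral Dirichlet trial function. Hence $\eps(h)\le F'$. Together with
(\ref{eq:cut}) and (\ref{eq:tile}), this proves (\ref{eq:periodic}).

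\medskip\noindent\emph{The momentum cutoff.}
Since $0\le\hat G-\hat G^a\le C\min(a^2,k^{-2})$, we have
$\|G_L-G_L^a\|_{L^2(\T)}\le Ca^{1/2}=CL^{-4}$. Let $H'$ be the periodic
Coulomb Hamiltonian for $N$ particles. By Sobolev's inequality and
(\ref{eq:onsager}),
$$
\pm(H-H')\le ChNL^{-4}\sum_i(1-\Delta_i)\le CL^{-1}(H'+CN).
$$
Thus $|E-E_L(N)|\le CN/L$. With (\ref{eq:periodic}) and
$|E_L(N)|\le CN$, this proves Proposition~\ref{prop:torus}.

\end{document}
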